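\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ocal}{\mathcal O}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A Szpiro Inequality for the Top Chern Class]{A Szpiro Inequality for
the Top Chern Class\\ of the Hodge Bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

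\begin{abstract}
For a complex family of $g$-dimensional abelian varieties over a
$g$-dimensional base we prove the sharp inequality
$2^g\,g!\,\deg\lambda_g\le\vol(K+D)$. Equality characterizes Hilbert modular
varieties. We deduce a sharp Milnor--Wood inequality for arbitrary flat
bundles on projective manifolds of every dimension.
\end{abstract}

\maketitle

\section{Introduction}

A non-isotrivial semi-stable family of elliptic curves over a complex curve
of genus $q$, with $s$ singular fibres, has at most $6(2q-2+s)$ nodes in its
fibres. This is Szpiro's inequality \cite{Sz}. It has two ingredients: the
relation $12\lambda=\delta$, which turns the number of nodes into the degree
of the Hodge bundle, and the estimate $2\deg\lambda\le 2q-2+s$.

Ekedahl and van der Geer \cite{EG} found what replaces the first ingredient
for principally polarized abelian varieties of dimension $g$. On the moduli
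space $\Acal_g'$ of degenerations of torus rank at most one they proved
\begin{equation}\label{EG}
\lambda_g=(-1)^g\zeta(1-2g)\,\delta_g .
\end{equation}
Here $\lambda_g$ is the top Chern class of the Hodge bundle, and $\delta_g$
counts the fibres that split as a product of $\mathbb G_m$ and an abelian
variety. So $\lambda_g$ measures how much a family with $g$ parameters
degenerates. The purpose of this paper is to supply the second ingredient: the
best possible bound for this number in terms of the canonical volume of the
base.

We work over $\CC$. Let $X$ be a smooth connected projective variety of
dimension $g$, let $D$ be a reduced divisor with simple normal crossings, and
put $U=X\setminus D$. Consider a polarized abelian scheme of relative
dimension $g$ over $U$ with unipotent monodromy around $D$. Its Hodge bundle
has a canonical extension $\EE$ to $X$, and we put $\lambda_i=c_i(\EE)$. The
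volume of a divisor $L$ on $X$ is $\vol(L)=\limsup_m g!\,h^0(mL)/m^g$. It
equals $L^g$ when $L$ is nef.

\begin{theorem}\label{main}
For every such family we have
$$
0\le\deg\lambda_g\le\frac{\vol(K_X+D)}{2^g\,g!}.
$$
\end{theorem}

Nothing is assumed about the positivity of $K_X+D$, about the period map, or
about the torus ranks of the degenerate fibres.

\begin{example}
If the family is given by a map $X\to\Acal_g'$, then \eqref{EG} turns the
theorem into a bound for $\deg\delta_g$. For $g=1,2,3$ we find
$$
\deg\delta_1\le 6\vol(K_X+D),\quad \deg\delta_2\le 15\vol(K_X+D),\quad
\deg\delta_3\le\tfrac{21}4\vol(K_X+D).
$$
The first of these is Szpiro's inequality.
\end{example}

For $g=1$ the extremal bases are the modular curves. Let $\HH$ be the upper
half plane. By a \emph{Hilbert modular variety} we shall mean a quotient
$\Gamma\backslash\HH^g$, where $\Gamma$ is a torsion free subgroup of finite
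index in $\mathrm{SL}_2(\Ocal_F)$ and $F$ is a product of totally real number
fields with $\dim_\QQ F=g$.

\begin{theorem}\label{equal}
Suppose that $2^gg!\deg\lambda_g=\vol(K_X+D)\ne0$. Then the period map takes
some finite \'etale cover of $U$ birationally to a Hilbert modular variety.
Conversely, equality holds for the standard family over a Hilbert modular
variety with neat $\Gamma$, if $(X,D)$ is a smooth toroidal compactification.
\end{theorem}

Up to sign, $\lambda_g$ is the Euler class of the flat bundle formed by the
first real cohomology groups of the fibres. When $D$ is empty, the bound
turns out to hold for every flat bundle.

\begin{theorem}\label{flat}
Let $X$ be a smooth projective variety of dimension $n$ and let $V$ be a flat
oriented real vector bundle of rank $2n$ on $X$. Then its Euler number
satisfies
$$
|e(V)|\le\frac{\vol(K_X)}{2^n\,n!}.
$$
The constant is optimal for every $n$.
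\end{theorem}

For $n=1$ this is Milnor's inequality \cite{Mi}. For a compact quotient of
$\HH^n$ we have $\vol(K_X)=n!\,|\chi_{\rm top}(X)|$, and we recover the sharp
inequality that Bucher and Gelander \cite{BG} proved by means of superrigidity
and bounded cohomology. When $K_X$ is nef, a bound with some constant
depending on $n$ follows from Gromov's estimates for the Euler class and the
simplicial volume; see \cite{Gr} and \cite[Prop.~2.3]{MZZ}.

There is a large literature on bounds for the first Chern class $\lambda_1$.
Over curves they are due to Faltings \cite{Fa} and Deligne \cite{De}. Over
bases of higher dimension, Viehweg and Zuo \cite{VZ} and M\"oller, Viehweg and
Zuo \cite{MVZ} bound the slope of $\EE$ under positivity assumptions on
$\Omega^1_X(\log D)$, and characterize certain Shimura varieties, among them
Hilbert modular ones, by equality. See \cite{CGT} for a recent extension and
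\cite{KM} for the Toledo invariant of more general representations. For $g=2$
the relation $\lambda_1^2=2\lambda_2$ brings Theorem~\ref{main} close to these
results. For $g\ge3$ the Chern forms do not satisfy the inequality that would
be needed to pass from $\lambda_1$ to $\lambda_g$; see Remark~\ref{ball}.

Like Keel and Sadun \cite{KS}, we represent $\lambda_g$ by a non-negative
differential form. We view this form as a singular metric on $K_X+D$, in the
spirit of Zuo's work \cite{Zu}, and compute its curvature. Theorem~\ref{main}
is thereby reduced to an inequality for the determinant of a matrix of linear
forms, Proposition~\ref{det}. Its proof, in Section~3, is the main point of
the paper. The last two sections treat the case of equality and flat bundles.

\section{The Proof of Theorem (1.1)}

Let $d\gamma=\pi^{-m}e^{-|v|^2}dv$ be the Gaussian measure on $\CC^m$. We give
$\CC[v_1,\dots,v_m]$ the inner product
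$\langle F,G\rangle=\int F\bar G\,d\gamma$. The adjoint of multiplication by
$v_j$ is $\partial_j=\partial/\partial v_j$. For an $m\times m$ matrix $Y$ let
$D_Y=\sum Y_{lj}v_j\partial_l$ be the derivative along the vector field
$v\mapsto Yv$. Then $D_Y^*=D_{Y^*}$, and the rule
$[\partial_l,v_j]=\delta_{lj}$ gives
\begin{equation}\label{wick}
\int\langle Yv,v\rangle\,|F|^2\,d\gamma=\tr(Y)\|F\|^2+\langle D_YF,F\rangle .
\end{equation}

\begin{proposition}\label{det}
Let $M$ be an $n\times n$ matrix of linear forms on $\CC^m$ whose determinant
$P$ is not the zero polynomial. Put
$$
A=\int MM^*\,d\gamma,\qquad R=\frac1{\|P\|^2}\int MM^*\,|P|^2\,d\gamma .
$$
Then $\det R\ge 2^n\|P\|^2$. If equality holds, then $R=2A$.
\end{proposition}

We assume this for the moment. We use the following facts about the Hodge
metric; see \cite{Sch}, \cite[\S5]{CKS} and \cite[\S5]{Ko}. The
Kodaira--Spencer map
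$$
\theta\colon\EE\to\EE^\vee\otimes\Omega^1_X(\log D)
$$
is symmetric. For tangent vectors $\xi,\eta$ at a point of $U$, the curvature
$\Theta$ of $\EE$ is given by Griffiths' formula
$$
\langle\Theta(\xi,\bar\eta)v,v'\rangle
=\langle\theta_\xi v,\theta_\eta v'\rangle .
$$
The norms of local sections of $\EE$ and $\EE^\vee$ grow at most like powers
of logarithms along $D$. Polynomials in the Chern forms of $\EE$ are
integrable, and as currents on $X$ they are closed and represent the
corresponding classes. Finally $c(\EE)c(\EE^\vee)=1$ in the cohomology of $X$;
see \cite{EV}.

Choose coordinates $z_1,\dots,z_g$ near a point of $U$ and an orthonormal
basis of the fibre of $\EE$. Then $\theta_a=\theta_{\partial/\partial z_a}$ is
a symmetric matrix. Let $M(v)$ be the $g\times g$ matrix whose $a$-th row is
$\theta_av$, and let $P$, $A$, $R$ be as in Proposition~\ref{det}. Write
$$
dV=\prod_{a=1}^g\frac{i}{2\pi}\,dz_a\wedge d\bar z_a,\qquad
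\Phi=\|P\|^2\,dV .
$$
The form $\Phi$ does not depend on the choices.

\begin{lemma}\label{form}
We have $\deg\lambda_g=\int_U\Phi$.
\end{lemma}

\begin{proof}
Put $\Omega=\frac i{2\pi}\Theta$. By Griffiths' formula
$$
\langle\Omega v,v\rangle
=\frac i{2\pi}\sum_{a,b}\bigl(M(v)M(v)^*\bigr)_{ab}\,dz_a\wedge d\bar z_b ,
$$
so $\langle\Omega v,v\rangle^g/g!=|P(v)|^2dV$. The formal identity
$\int e^{\langle Yv,v\rangle}d\gamma=\det(1-Y)^{-1}$ holds for matrices over
any commutative $\CC$-algebra, and in particular for $Y=\Omega$. Hence $\Phi$
is the part of top degree of $\det(1-\Omega)^{-1}$. This form represents
$c(\EE^\vee)^{-1}=c(\EE)$.
\end{proof}

In particular $\deg\lambda_g\ge0$. We may assume that the Zariski open set
$U^\circ\subset U$ on which $P\ne0$ is not empty, since otherwise
$\deg\lambda_g=0$.

For a holomorphic section $s$ of a hermitian vector bundle we have, away from
its zeros,
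\begin{equation}\label{levi}
\partial\bar\partial\log\|s\|^2\,(\xi,\bar\xi)=
\frac{-\langle\Theta(\xi,\bar\xi)s,s\rangle+\|(\nabla_\xi s)^\perp\|^2}
{\|s\|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $s$. We apply this to $P$,
which is a local holomorphic section of $\Sym^g\EE^\vee\otimes\det\EE^\vee$.
On this bundle $-\Theta(\xi,\bar\xi)$ acts as $D_Y+\tr Y$, with
$Y=\theta_\xi^*\theta_\xi$. Write $dd^c=\frac i{2\pi}\partial\bar\partial$. By
\eqref{wick} we obtain
\begin{equation}\label{ricci}
dd^c\log\|P\|^2\ \ge\ \frac i{2\pi}\sum_{a,b}R_{ab}\,dz_a\wedge d\bar z_b
\qquad\text{on }U^\circ .
\end{equation}

Near an arbitrary point of $X$, let $D$ be given by $z_1\cdots z_r=0$ and
write $\Phi=e^{\varphi}\,|z_1\cdots z_r|^{-2}dV$. The functions $\varphi$ are
the weights of a singular metric on $K_X+D$. By \eqref{ricci} they are
plurisubharmonic on $U$. As $\theta$ has logarithmic poles, $e^\varphi$ grows
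at most like a power of logarithms. So for $\epsilon>0$ the function
$\varphi+\epsilon\log|z_1\cdots z_r|$ is bounded above, and it extends to a
plurisubharmonic function. On a small polydisc it is bounded by its supremum
over the distinguished boundary. Letting $\epsilon\to0$ we see that $\varphi$
itself is bounded above, and so extends.

Thus $dd^c\varphi$ is a closed positive current in the class of $K_X+D$.
Boucksom \cite[Thm.~1.2]{Bo} proved that $\int_XT_{ac}^g\le\vol(L)$ for every
closed positive current $T$ in the class of a line bundle $L$, where $T_{ac}$
is the absolutely continuous part. Together with \eqref{ricci} and
Proposition~\ref{det} this gives
\begin{equation}\label{chain}
\vol(K_X+D)\ge\int_{U^\circ}(dd^c\varphi)^g\ge
g!\int_{U^\circ}\det R\ dV\ge 2^g\,g!\int_{U^\circ}\Phi .
\end{equation}
By Lemma~\ref{form} this is Theorem~\ref{main}. \qed

\begin{corollary}
Suppose that at one point of $U$ there is a vector $v$ in the fibre of $\EE$
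for which $\xi\mapsto\theta_\xi v$ is bijective. Then
$\vol(K_X+D)\ge2^gg!$.
\end{corollary}

\begin{proof}
By Lemma~\ref{form} the integer $\deg\lambda_g$ is positive.
\end{proof}

This bound is attained by the $g$-th power of the modular curve of level $3$.

\begin{remark}\label{ball}
i) When $D$ is empty, the proof applies word for word to any polarized real
variation of Hodge structure of rank $2g$ and of type $(1,0),(0,1)$.

ii) Let $\omega=\frac i{2\pi}\sum A_{ab}\,dz_a\wedge d\bar z_b$ be the Chern
form of $\lambda_1$. On a Hilbert modular variety $\omega^g=g!\,\Phi$. But if
the $\theta_a$ span the quadratic forms divisible by $v_1$, then $P$ is a
multiple of $v_1^g$ and $\omega^g=2^{g-1}\Phi$. So the inequality
$\omega^g\ge g!\,\Phi$ fails for $g\ge3$.

iii) Theorem~\ref{main} is false in characteristic $p$, since pulling a family
back by Frobenius multiplies $\deg\lambda_g$ by $p^g$.
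\end{remark}

\section{An inequality for determinants}

In this section we prove Proposition~\ref{det}. If the entries of $M$ are
multiples of distinct variables, then $\|P\|^2$ is a permanent, and the
inequality can be obtained from Radhakrishnan's entropy proof of Bregman's
theorem \cite{Ra}, in which the rows are exposed one by one. In general the
terms of the determinant interfere, and there is no random permutation to
expose. Instead we consider all minors together and let their mean size grow
from $0$ to $n$, rescaling the rows and the variables on the way. The use of
triangular matrices to rescale the variables comes from the theory of moment
polytopes; see \cite{Ne} and \cite{BF}.

Let $\Lambda$ be the exterior algebra on orthonormal vectors $e_1,\dots,e_n$.
Let $\varepsilon_a$ be the operator $e_a\wedge{}$ and $\iota_a$ its adjoint.
Given an $n\times n$ matrix $N$ of linear forms, we regard its $i$-th column
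as the element $N_i=\sum_aN_{ai}\otimes e_a$ of $\CC[v]\otimes\Lambda$. For
$S\subset\{1,\dots,n\}$ put $\psi_S=\psi_S(N)=\bigwedge_{i\in S}N_i$. Then
$$
Z(N)=\sum_S\|\psi_S\|^2
$$
is the sum of the squared norms of all minors of $N$, including the empty
minor $1$. For an operator $T$ on $\CC[v]\otimes\Lambda$ we write
$$
[T]=Z(N)^{-1}\sum_S\langle T\psi_S,\psi_S\rangle .
$$
We put $\phi_a=[\varepsilon_a\iota_a]$ and $\kappa=\sum_a\phi_a$. The number
$\kappa$ is the mean of $|S|$ for the weights $\|\psi_S\|^2$, so it also
equals $[\sum_jv_j\partial_j]$.

\begin{lemma}\label{anti}
Assume $0<\kappa<n$. Let $N'$ be a second matrix of linear forms, with
$\int N'N'^*d\gamma=\diag(\alpha'_1,\dots,\alpha'_n)$, and put
$$
u=Z(N)^{-1}\sum_S\Bigl\langle\frac{d}{d\epsilon}\Big|_{\epsilon=0}
\psi_S(N+\epsilon N'),\ \psi_S(N)\Bigr\rangle .
$$
Regard the entries of $N'$ as multiplication operators. Then
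$$
\frac{n\,|u|^2}{\kappa(n-\kappa)}\le
\sum_{a,i}\bigl[N'_{ai}(N'_{ai})^*\bigr]+\sum_a\alpha'_a(1-\phi_a).
$$
\end{lemma}

\begin{proof}
Let $C_i=\sum_aN'_{ai}\otimes\varepsilon_a$. The usual commutation rules give
$$
C_iC_i^*+C_i^*C_i=\sum_aN'_{ai}(N'_{ai})^*
+\sum_{a,b}\langle N'_{ai},N'_{bi}\rangle\,\iota_b\varepsilon_a .
$$
Hence the right hand side in the lemma equals $\sum_i[C_iC_i^*+C_i^*C_i]$.

For $i\in S$ let $\psi_{S,i}=\pm\psi_{S\setminus\{i\}}$, with the sign for
which $\psi_S=N_i\wedge\psi_{S,i}$. For $i\notin S$ let $\psi_{S,i}=0$. Then
$$
Z(N)\,u=\sum_S\sum_{i\in S}\langle C_i\psi_{S,i},\psi_S\rangle
=\sum_S\sum_{i=1}^n\langle\psi_{S,i},C_i^*\psi_S\rangle .
$$
We have $\sum_S\sum_{i\in S}\|\psi_S\|^2=\kappa Z(N)$ and
$\sum_{S,i}\|\psi_{S,i}\|^2=(n-\kappa)Z(N)$. The Cauchy--Schwarz inequality,
applied to each of the two expressions for $u$, yields
\begin{equation}\label{CS}
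\frac{|u|^2}{\kappa}\le\sum_i[C_i^*C_i],\qquad
\frac{|u|^2}{n-\kappa}\le\sum_i[C_iC_i^*].
\end{equation}
Now add these inequalities.
\end{proof}

We return to $M$ and $P$. After a unitary change of the variables, the
positive semi-definite matrix
$\langle v_j\partial_lP,P\rangle/\|P\|^2$ is diagonal, with entries
$k_1\ge\dots\ge k_m\ge0$. By Euler's identity $\sum k_j=n$. If we write
$M=\sum_jv_jM^{(j)}$, then
$$
A=\sum_jM^{(j)}M^{(j)*},\qquad R=A+B,\qquad B=\sum_jk_jM^{(j)}M^{(j)*}.
$$
The matrix $A$ is positive definite because $P\ne0$.

If $k_j=0$, then $P$ does not involve $v_j$. Setting $v_j=0$ in $M$ preserves
$P$ and $B$, and it strictly decreases $\det R$ unless $M^{(j)}=0$. So for
both assertions of the proposition we may assume that all $k_j$ are positive.
Then $P$ is not constant in any direction, and so $v\mapsto M(v)$ is
injective.

Replacing $M$ by $LM$ with $L\in\mathrm{GL}_n(\CC)$ multiplies both $\det R$
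and $\|P\|^2$ by $|\det L|^2$. It replaces $A$ and $B$ by $LAL^*$ and $LBL^*$.
We may therefore also assume that
$$
A=\diag(\alpha_a),\qquad B=\diag(\beta_a),\qquad
\alpha_a=1-d_a,\qquad\beta_a=1+d_a,
$$
with $|d_a|\le1$. Now $\det R=2^n$. We have to show that $\|P\|\le1$, and that
equality forces all $d_a$ to vanish.

Let $\mathcal B$ be the group of upper triangular $m\times m$ matrices with
positive diagonal entries, and put $\chi(b)=\prod_jb_{jj}^{2k_j}$.

\begin{lemma}\label{borel}
For $b\in\mathcal B$ we have $\|P\circ b\|^2\ge\chi(b)\|P\|^2$.
\end{lemma}

\begin{proof}
Let $Y=\frac12\log(bb^*)$. Then $e^{-Y}b$ is unitary, so
$\|P\circ b\|=\|e^{D_Y}P\|$. Since $D_Y$ is self-adjoint, Jensen's inequality
gives
$$
\log\frac{\|P\circ b\|^2}{\|P\|^2}\ge
\frac{2\langle D_YP,P\rangle}{\|P\|^2}=2\sum_jk_jY_{jj}.
$$
Put $Q=(bb^*)^{-1}=e^{-2Y}$. Its upper left $r\times r$ block has determinant
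$\prod_{j\le r}b_{jj}^{-2}$. Let $x_1,\dots,x_r\in\CC^r\subset\CC^m$ be an
orthonormal eigenbasis of this block. By Jensen's inequality again,
$$
-2\sum_{j\le r}Y_{jj}=\sum_{j\le r}\langle(\log Q)x_j,x_j\rangle\le
\sum_{j\le r}\log\langle Qx_j,x_j\rangle=-2\sum_{j\le r}\log b_{jj}.
$$
Multiply by $k_r-k_{r+1}\ge0$, where $k_{m+1}=0$, and sum over $r$. The result
is $2\sum_jk_jY_{jj}\ge\log\chi(b)$.
\end{proof}

\begin{lemma}\label{calc}
Let $p(t)=e^{t-1/2}-1$ and $q(t)=2t-1$. For $|d|\le1$ put
$$
H(d)=\int_0^1\Bigl(\frac{1+d\cdot q(t)}{1+d\cdot p(t)}-1
+\log\bigl(1+d\cdot p(t)\bigr)\Bigr)\,dt .
$$
Then $H(0)=0$, and $H(d)<0$ for $d\ne0$.
\end{lemma}

\begin{proof}
We have $p=e^{q/2}-1$ and $|q|\le1$. Hence $|p|<2/3$, and $0<p/q<2/3$ for
$q\ne0$. Differentiating, and subtracting $\int_0^1q\,dt=0$, we get
$$
H'(d)=\int_0^1\frac{q+d\cdot p^2}{(1+d\cdot p)^2}\,dt
=-d\int_0^1\frac{pq\,(2-p/q+d\cdot p)}{(1+d\cdot p)^2}\,dt .
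$$
The last integrand is positive for $t\ne1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{det}]
For $0\le t\le1$ put $w_a(t)=1/(1+d_a\,p(t))$. These positive functions
satisfy
\begin{equation}\label{ode}
(\log w_a)'=\alpha_aw_a-1 .
\end{equation}
For $b\in\mathcal B$ define
$$
N_{t,b}(v)=\diag\bigl(\sqrt{w_a(t)}\,\bigr)\,M(bv),\qquad
F(t,b)=\log Z(N_{t,b})-t\log\chi(b),
$$
and let $G(t)=\inf_bF(t,b)$ for $0<t<1$.

We first look at the two ends of the interval. Taking for $b$ a small scalar
matrix shows that $\limsup_{t\to0}G(t)\le0$. The empty minor and the full
minor give, by Lemma~\ref{borel},
\begin{equation}\label{lower}
Z(N_{t,b})\ge1,\qquad Z(N_{t,b})\ge\chi(b)\,\|P\|^2\prod_aw_a(t).
\end{equation}
Hence $G(t)\ge t\log\bigl(\|P\|^2\prod_aw_a(t)\bigr)$.

Next we show that the infimum is attained. As $v\mapsto M(v)$ is injective,
the minors of size at most one give $Z(N_{t,b})\ge1+c\|b\|^2$ for some $c>0$.
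With \eqref{lower} we obtain, for some constant $c'$,
$$
F(t,b)\ge(1-t)\log(1+c\|b\|^2)-c',\qquad F(t,b)\ge-t\log\chi(b).
$$
Let $t$ vary in a compact subinterval of $(0,1)$. Then an upper bound for
$F(t,b)$ bounds $\|b\|$ from above and $\chi(b)$ from below. Since all $k_j$
are positive, it confines $b$ to a compact subset of $\mathcal B$. It follows
that the infimum is a minimum and that $G$ is locally Lipschitz. Wherever $G$
is differentiable, $G'(t)=\partial_tF(t,b)$ for any minimizer $b$.

Fix such a pair $(t,b)$ and take $N=N_{t,b}$. By \eqref{ode},
\begin{equation}\label{Gprime}
G'(t)=-\log\chi(b)+\sum_a\phi_a(\alpha_aw_a-1).
\end{equation}
The derivative of $F(t,be^{\epsilon Y})$ at $\epsilon=0$ vanishes for every
upper triangular $Y$ with real diagonal. This says that
$\operatorname{Re}\,[D_Y]=t\sum_jk_jY_{jj}$. Since the matrix
$[v_j\partial_l]$ is hermitian, we conclude that
\begin{equation}\label{moment}
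[v_j\partial_l]=t\,k_j\,\delta_{jl}\qquad\text{for all }j,l .
\end{equation}
In particular $\kappa=\sum_a\phi_a=tn$.

We apply Lemma~\ref{anti} with
$N'(v)=N(b^{-1}v)=\diag(\sqrt{w_a})M(v)$, for which $\alpha_a'=w_a\alpha_a$.
Here $(N+\epsilon N')(v)=N(v+\epsilon b^{-1}v)$. So by \eqref{moment} and the
inequality of the arithmetic and geometric means,
$$
u=[D_{b^{-1}}]=t\sum_j\frac{k_j}{b_{jj}}\ge tn\,\chi(b)^{-1/(2n)}.
$$
By \eqref{moment} we also have
$\sum_i[N'_{ai}(N'_{ai})^*]=t\,w_a\beta_a$. The lemma therefore gives
$$
\frac t{1-t}\,\chi(b)^{-1/n}\le
\frac1n\sum_aw_a\bigl(t\beta_a+(1-\phi_a)\alpha_a\bigr).
$$
We take logarithms and use $\log x\le x-1$:
$$
-\log\chi(b)\le n\log\frac{1-t}t
+\sum_a\Bigl(w_a\bigl(t\beta_a+(1-\phi_a)\alpha_a\bigr)-1\Bigr).
$$
We have no control over the individual numbers $\phi_a$. But when we insert
this bound in \eqref{Gprime} the terms $\phi_a\alpha_aw_a$ cancel, which is
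the reason for the choice \eqref{ode}. Only $\sum\phi_a=tn$ remains, and we
find
$$
G'(t)\le n\log\frac{1-t}t+\sum_a\bigl(w_a(t\beta_a+\alpha_a)-1-t\bigr).
$$
As $t\beta_a+(1-t)\alpha_a=1+d_aq$, equation \eqref{ode} shows that the $a$-th
summand equals
$$
w_a(1+d_aq)-1-\log w_a+(t\log w_a)' .
$$
Its integral over $[0,1]$ is $H(d_a)+\log w_a(1)$. The integral of
$\log((1-t)/t)$ is zero. Comparing with the behaviour of $G$ at the two ends,
we arrive at
$$
\log\|P\|^2\le\sum_aH(d_a).
$$
By Lemma~\ref{calc} this proves both assertions.
\end{proof}

\section{The case of equality}

We first check the converse statement in Theorem~\ref{equal}. On a Hilbert
modular variety the period map is locally the diagonal embedding of $\HH^g$ in
the Siegel space. On a smooth toroidal compactification $K_X+D=2\lambda_1$,
which is nef, and $\omega^g=g!\,\Phi$. So
$\vol(K_X+D)=2^g\deg\lambda_1^g=2^gg!\deg\lambda_g$.

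For the direct statement we need one more piece of linear algebra.

\begin{lemma}\label{diag}
Let $\theta_1,\dots,\theta_g$ be symmetric $g\times g$ matrices, and define
$M$, $P$ and $A$ as in Section~2. Assume that $A=1$, that
$\sum_a\theta_a^*\theta_a=1$, and that $\|P\|=1$. Then, in a suitable
orthonormal basis, the bilinear forms $\theta_a$ span the space of diagonal
forms.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{anti} with $N=N'=\sqrt z\,M$ for $z>0$. Then $u=\kappa$, and
the right hand side is $z\kappa+z(g-\kappa)$. So $\kappa\le gz/(1+z)$. Since
$\kappa=z\frac d{dz}\log Z(\sqrt zM)$, the function $Z(\sqrt zM)/(1+z)^g$ is
non-increasing. It tends to $1$ both at $0$ and at $\infty$. Hence it is
constant, and we have equality in \eqref{CS}.

Take $z=1$. Equality in the second inequality of \eqref{CS} means that
$C_i^*\psi_S=c\,\psi_{S,i}$ for all $i$ and $S$, with one constant $c$. Write
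the $i$-th column of $M$ as $\mu_iv$, with a $g\times g$ matrix $\mu_i$. The
sets $S$ with one element give $\tr(\mu_i^*\mu_j)=c\,\delta_{ij}$. A direct
computation now gives
$$
C_i^*(\mu_jv\wedge\mu_kv)=c\,(\delta_{ij}\mu_kv-\delta_{ik}\mu_jv)
+(\mu_k\mu_i^*\mu_j-\mu_j\mu_i^*\mu_k)v .
$$
So the sets with two elements give $\mu_j\mu_i^*\mu_k=\mu_k\mu_i^*\mu_j$ for
all $i,j,k$. By this relation and its adjoint, the matrices $\mu_i^*\mu_j$
commute with each other. They form a set closed under adjoints, so they have a
common orthonormal eigenbasis $x_1,\dots,x_g$.

The $g$ subspaces $\sum_i\CC\,\mu_ix_l$ of $\CC^g$ are mutually orthogonal,
and they are non-zero because $\sum\theta_a^*\theta_a=1$. Hence they are
lines. After a unitary change of the tuple $(\theta_a)$ we thus have
$\theta_ax_l=0$ for $a\ne l$. Being symmetric, $\theta_a$ is diagonal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equal}]
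By assumption all the inequalities in \eqref{chain} are equalities. From
\eqref{ricci} and Proposition~\ref{det} we get
\begin{equation}\label{KE}
\|P\|^2=\det A,\qquad dd^c\varphi=2\omega\qquad\text{on }U^\circ .
\end{equation}

We show first that the period map lands in a polydisc. The function $\det A$
is the squared norm of the holomorphic section
$s=\theta_1\wedge\dots\wedge\theta_g$ of
$\bigwedge^g(\EE^\vee\otimes\EE^\vee)$. Choose the coordinates so that $A=1$
at a given point of $U^\circ$. Put $\Sigma=\sum_a\theta_a^*\theta_a$, so that
$\tr\Sigma=g$. The symmetry of the $\theta_a$ gives
$-\langle\Theta(\xi,\bar\xi)s,s\rangle=2\tr(\Sigma\,\theta_\xi^*\theta_\xi)$.
Summing \eqref{levi} over the coordinate directions and using \eqref{KE}, we
obtain
$$
2g=2\tr(\Sigma^2)+\sum_a\|(\nabla_as)^\perp\|^2 .
$$
But $\tr(\Sigma^2)\ge g$, with equality only for $\Sigma=1$. So $\Sigma=1$ and
the line spanned by $s$ is parallel. The second fact says that the period map
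is a totally geodesic immersion on $U^\circ$. By Lemma~\ref{diag} it is
tangent to a translate of the diagonal $\HH^g$ in the Siegel space. By
analytic continuation the whole universal cover $\tilde U$ is mapped to this
polydisc, and the image contains an open subset of it.

Let $V$ be the rational cohomology $H^1$ of a fibre. The polydisc corresponds
to an orthogonal decomposition of $V_\RR$ into $g$ planes. The real
endomorphisms that respect the Hodge structures at all points of $\tilde U$
are the scalars on these planes, and they form an algebra $\RR^g$. The
monodromy normalizes this algebra. So it centralizes it on a finite \'etale
cover $U'$ of $U$.

Let $F$ be the commutant of $\pi_1(U')$ in $\operatorname{End}(V)$. By the
theorem of the fixed part \cite{Sch}, the Hodge components of an element of
$F_\CC$ are flat. A flat endomorphism of type $(1,-1)$ kills $V^{1,0}$ at all
points of $\tilde U$, and these subspaces span $V_\CC$. So $F$ is of type
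$(0,0)$, and $F\otimes\RR=\RR^g$. Thus $F$ is a product of totally real fields
and $V\cong F^2$. After passing to a further cover, the period map is a
dominant and generically finite map from $U'$ to a Hilbert modular variety
$\Gamma\backslash\HH^g$, where $\Gamma$ preserves the integral cohomology. It
is algebraic by Borel's theorem \cite{Bor}.

Let $W$ be the normalization of $\Gamma\backslash\HH^g$ in the function field
of $U'$. We claim that $W\to\Gamma\backslash\HH^g$ is \'etale. This will show
that $W$ is a Hilbert modular variety and finish the proof. If the claim
fails, then by purity the map ramifies along a prime divisor of $W$. Blowing
up $X$ and replacing $D$ by its reduced preimage changes neither side of our
equality. So we may assume that this divisor lies over a prime divisor $E_0$
of $X$. The class $\lambda_1$ is the pullback of an ample class on the Satake
compactification of the moduli space, and $E_0$ is not contracted there. Hence
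$\lambda_1$ is nef and $\lambda_1^{g-1}\cdot E_0>0$.

By \eqref{KE} and the support theorem we have $dd^c\varphi=2\omega+[E]$ on
$X$, with an effective real divisor $E$. This divisor contains $E_0$. Indeed,
if $E_0\not\subset D$, then the period map ramifies along $E_0$, so that
$\Phi=\omega^g/g!$ vanishes there. If $E_0\subset D$, then the monodromy
around $E_0$ is finite and unipotent, hence trivial. In that case $\Phi$ is
smooth at the general point of $E_0$. In both cases $e^\varphi$ vanishes to
positive order along $E_0$. Therefore $\lambda_1^{g-1}\cdot E>0$.

For a nef and big class $L$, the derivative of $\vol(L+\epsilon E)$ at
$\epsilon=0$ is $g\,L^{g-1}\cdot E$; see \cite{BFJ}. It follows that
$$
\vol(K_X+D)=\vol(2\lambda_1+E)>2^g\int_U\omega^g=2^gg!\deg\lambda_g ,
$$
contrary to our assumption.
\end{proof}

\section{Flat bundles}

We reduce Theorem~\ref{flat} to the inequality of Section~2 in two steps.
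Throughout, $X$ is smooth and projective and cohomology has rational
coefficients. The first step is the real form of Simpson's theorem that every
local system can be deformed to a variation of Hodge structure \cite{Si1}.

\begin{lemma}\label{deform}
Every flat real vector bundle on $X$ is isomorphic, as a topological vector
bundle, to a direct sum of flat bundles each of which either has a flat
complex structure or underlies a polarized real variation of Hodge structure.
\end{lemma}

\begin{proof}
Semisimplification does not change the topological bundle. An irreducible real
local system that is not absolutely irreducible has a flat complex structure.
So let $V$ be absolutely irreducible. It has a real harmonic metric \cite{Co},
and $V_\CC$ corresponds to a stable Higgs bundle $(\mathcal E,\theta)$
\cite{Si1}. The bilinear extension of the metric is a non-degenerate
holomorphic symmetric form $Q$ on $\mathcal E$, for which $\theta$ is
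symmetric.

For $t>0$ the harmonic metric of $(\mathcal E,t\theta)$ is unique up to a
scalar, so it can be taken compatible with $Q$. The two then define a real
structure on $\mathcal E$ which exchanges $\theta$ and $\theta^*$, and which
is therefore flat. We obtain a real local system $V_t$. As a bundle it is a
real form of $\mathcal E$ on which $Q$ is positive definite, and so it is
isomorphic to $V$.

As $t\to0$, the characters of the $V_t$ converge to the character of a
polarized complex variation of Hodge structure \cite{Si1}, \cite{Si2}. A
sequence of semisimple real representations with convergent characters has a
subsequence which converges after conjugation by real matrices: take the
conjugates of minimal norm \cite{RS}. Nearby representations define isomorphic
bundles. Hence $V$ is isomorphic as a bundle to a semisimple real local system
$V_0$ whose complexification underlies a polarized complex variation.

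By \cite[1.13]{De}, each irreducible summand of $V_0\otimes\CC$ underlies a
polarized complex variation, which is unique up to renumbering. If the summand
is defined over $\RR$, this uniqueness makes it a polarized real variation.
The other irreducible summands of $V_0$ have flat complex structures.
\end{proof}

The second step says that only weight one matters. In odd weight the argument
is a variant of Bott's vanishing theorem for foliations.

\begin{lemma}\label{weight}
Let $V$ be an oriented local system underlying a polarized real variation of
Hodge structure on $X$. If its Euler class is not zero, then, up to a Tate
twist, $V$ is of type $(1,0),(0,1)$.
\end{lemma}

\begin{proof}
The rank is an even number $2r$. Suppose that the weight is even. Then $V$ has
a flat non-degenerate quadratic form. Split $V$ smoothly into a positive and a
negative definite part, $V=V^+\oplus V^-$. The $\mathrm{SO}_{2r}(\CC)$-bundle
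$V_\CC$ reduces to the euclidean bundle $V^+\oplus iV^-$, which is isomorphic
to $V$. Its Euler class can be computed from the Pfaffian of the curvature of
any $\mathrm{SO}_{2r}(\CC)$-connection. Since there is a flat one, the class
vanishes.

So the weight is an odd number $2k-1$. Let $\mathcal F^\bullet$ be the Hodge
filtration. As a real bundle $V$ is isomorphic to $\mathcal F^k$, so its Euler
class is $\pm c_r(\mathcal F^k)$. Let $\PP(\mathcal F^k)$ be the bundle of
lines and $h=c_1(\Ocal(1))$. Since
$c(\mathcal F^k)\,c((\mathcal F^k)^\vee)=1$, the Euler class is, up to sign,
the push-forward of $h^{2r-1}$.

Local flat frames give holomorphic maps from open subsets of
$\PP(\mathcal F^k)$ to $\PP^{2r-1}$. They differ by constant linear
transformations, and $\Ocal(1)$ is pulled back along them. The class $h$ is
represented in $H^1(\Omega^1)$ by a \v Cech cocycle of forms
$d\log(\ell/\ell')$, where $\ell$ and $\ell'$ are flat linear forms. Hence
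$h^{2r-1}$ is represented by a cocycle of holomorphic $(2r-1)$-forms pulled
back from $\PP^{2r-1}$. By Griffiths transversality these maps have rank at
most $\operatorname{rk}\mathcal F^{k-1}-1$. If $\mathcal F^{k-1}$ is not the
whole bundle, then the cocycle is zero, and $h^{2r-1}=0$ by Hodge theory. So
$\mathcal F^{k-1}$ is the whole bundle, and the only Hodge types are $(k,k-1)$
and $(k-1,k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
Assume $e(V)\ne0$, and write $V\cong\bigoplus V_j$ as in Lemma~\ref{deform}.
On a finite \'etale cover on which all the $V_j$ are orientable, each of them
has a non-zero Euler class. The Chern classes of a flat complex bundle vanish,
so no $V_j$ has a flat complex structure. By Lemma~\ref{weight} the sum
$\bigoplus V_j$ underlies a polarized real variation of type $(1,0),(0,1)$ on
$X$. Its Hodge bundle has rank $n$ and is isomorphic to $V$ as a real bundle.
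So $|e(V)|=\deg\lambda_n$, and the inequality follows from
Theorem~\ref{main} and Remark~\ref{ball}~i).

Finally, let $X=C_1\times\dots\times C_n$ be a product of curves of genera
$q_j\ge2$. Each $C_j$ carries a flat plane bundle with Euler number $q_j-1$
\cite{Mi}. Their sum on $X$ has Euler number $\prod(q_j-1)$, while
$\vol(K_X)=2^nn!\prod(q_j-1)$. So the constant cannot be improved.
\end{proof}

\end{document}
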